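\documentclass[a4paper]{amsart}
\usepackage[british]{babel}
\usepackage[OT2,T1]{fontenc}
\usepackage{amssymb,mathtools,hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ass}[equation]{Assumption}
\newtheorem{ques}[equation]{Question}
\newtheorem{notconv}[equation]{Notation and Conventions}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{exa}[equation]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\Fcal}{\mathcal F}
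\newcommand{\Ncal}{\mathcal N}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Mfr}{\mathfrak M}
\newcommand{\Ufr}{\mathfrak U}
\newcommand{\Nfr}{\mathfrak N}
\newcommand{\Bfr}{\mathfrak B}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\triv}{\mathbf 1}
\DeclareMathOperator{\Hrm}{H}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ir}{Ir}

\title[Minimalist conjecture for Artin twists]{On the minimalist conjecture for the Hasse--Weil--Artin $L$-functions in characteristic $p>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
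\keywords{Conjecture of Birch and Swinnerton-Dyer over global function fields, Hasse--Weil--Artin $L$-functions, non-vanishing, Hurwitz spaces, Conway--Parker theorem}
\subjclass[2020]{11G40, 14G10, 11R58, 14H30.}

\begin{abstract}
Let $A$ be an abelian variety with tame reduction over a global function field $K$ of characteristic $p$, and let $G$ be any finite group of order prime to $p$. We show that if the constant field is large enough, then for all but an arbitrarily small proportion of the $G$-extensions $L/K$ with many branch points, every non-trivial Artin twist of $A$ has the least order of vanishing at $s=1$ that root numbers permit. The constant field is kept fixed as the number of branch points grows. We deduce that $\Sha(A/L)$ is finite for most members of large families of extensions, including non-solvable ones, so that the known BSD-type formulae for Hasse--Weil--Artin $L$-values no longer need this hypothesis there.

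The proof combines the homological stability theorem of Landesman and Levy with a Conway--Parker theorem for coverings twisted by a local system, in which the connected components are told apart by a cup product.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
For an abelian variety $A$ over a global function field $K$, the line of work that begins with Tate \cite{Tate66} and ends with Kato--Trihan \cite{KT} reduces the conjecture of Birch and Swinnerton-Dyer (the \emph{BSD conjecture}) to the finiteness of $\Sha(A/K)$. The same finiteness, now over a finite Galois extension $L/K$, is the standing hypothesis of the equivariant theory. Granting it, Burns, Kakde and Kim \cite{BKK} proved their refined BSD conjecture up to torsion, and Kim, Tan, Trihan and Tsoi \cite{KTTT} derived an explicit formula for the leading term of the Hasse--Weil--Artin $L$-function $L(A,\psi,s)$ at $s=1$. The hypothesis is hard to check. In those examples of \cite[\S8]{KTTT} where it is verified, either $A$ is constant or $L/K$ is built from a Kummer extension and a constant one.

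One expects that a typical twist vanishes no more than its functional equation forces it to. For quadratic twists this is the \emph{minimalist conjecture}, going back to Goldfeld. If the non-trivial twists do not vanish at all, then finiteness of $\Sha$ passes from $K$ to $L$. We are thus led to ask the following.

\begin{ques}\label{q:main}
Fix an abelian variety $A$ over $K$ and a finite group $G$. What are the orders of vanishing of the $L(A,\psi,s)$ at $s=1$ for a typical extension $L/K$ with Galois group $G$, and is $\Sha(A/L)$ typically finite?
\end{ques}

To state our answer we need some notation. Let $X_0$ be a smooth projective geometrically connected curve over a finite field $k_0$ of characteristic $p$, with function field $K_0$. For a finite extension $k=\FF_q$ of $k_0$ we write $X$ and $K$ for the base changes to $k$. Fix an abelian variety $A$ over $K_0$, a non-empty finite set $S$ of places of $K_0$, a finite group $G$, and a union $c=c_1\sqcup\dots\sqcup c_u$ of non-trivial conjugacy classes which generates $G$.

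\begin{ass}\label{ass:tame}
The order of $G$ is prime to $p$, and $A$ has good reduction outside $S$ and tame reduction at $S$.
\end{ass}

Tame reduction means that wild inertia acts trivially on $T_\ell A$ for $\ell\ne p$. It is automatic if $A$ is semistable or if $p>2\dim A+1$.

For $\bn=(n_1,\dots,n_u)\in\ZZ_{>0}^u$, let $\Fcal_\bn(q)$ be the set of $G$-extensions $L/K$ with constant field $k$ that are unramified at $S$ and whose geometric branch locus consists of $n_j$ points of type $c_j$ for each $j$; \emph{cf.} Definition~\ref{def:family}.

The endomorphisms of $A$ decompose its Tate module as
\[
V_\ell A\otimes\overline\QQ_\ell=\bigoplus_\sigma\sigma\otimes V_\sigma,
\]
where $\sigma$ runs over the simple $\End(A/K)\otimes\overline\QQ$-modules and the $V_\sigma$ are irreducible Galois representations. Accordingly $L(A,\psi,s)=\prod_\sigma L(A_\sigma,\psi,s)^{\dim\sigma}$. We call the pair $(\sigma,\psi)$ \emph{symplectic} if $V_\sigma\otimes V_\psi$ has a non-degenerate equivariant alternating pairing with values in $\overline\QQ_\ell(1)$. In that case $L(A_\sigma,\psi,s)$ has a root number $w(A_\sigma,\psi)=\pm1$.

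\begin{thm}[\emph{Cf.} Theorem~\ref{th:main}]\label{th:intro}
Suppose that Assumption~\ref{ass:tame} holds, and let $\varepsilon>0$. There are $q_0$ and $n_0$ such that, whenever $q\geqslant q_0$ and $\min_j n_j\geqslant n_0$, all but at most $\varepsilon|\Fcal_\bn(q)|$ of the extensions $L\in\Fcal_\bn(q)$ satisfy
\[
\ord_{s=1}L(A_\sigma,\psi,s)=
\begin{cases}
1&\text{if $(\sigma,\psi)$ is symplectic and $w(A_\sigma,\psi)=-1$,}\\
0&\text{otherwise,}
\end{cases}
\]
simultaneously for all $\sigma$ and all non-trivial irreducible representations $\psi$ of $G$.
\end{thm}

The point is that $q_0$ does not depend on $\bn$, so the theorem describes extensions of growing conductor of one global field. No condition is placed on the endomorphisms or the monodromy group of $A$, on the genus of $X$, or on the structure of $G$. We obtain the following cases of the BSD conjecture.

\begin{cor}[\emph{Cf.} Corollary~\ref{cor:BSD}]\label{cor:intro}
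For $q$ and $\bn$ as in Theorem~\ref{th:intro}, the following hold for all but at most $\varepsilon|\Fcal_\bn(q)|$ of the $L\in\Fcal_\bn(q)$.
\begin{enumerate}
\item If $|G|$ is odd, then $\rk A(L)=\rk A(K)$, and $\Sha(A/L)$ is finite provided that $\Sha(A/K)$ is.
\item If $G$ has no subgroup of index $2$, $\End(A/K)=\ZZ$ and $L(A/K,1)\ne0$, then $A(L)$ and $\Sha(A/L)$ are finite.
\item If $G=S_m$ and $A$ is a non-isotrivial elliptic curve with $L(A/K,1)\ne0$, then the full BSD conjecture holds for $A$ over the degree $m$ field $L^{S_{m-1}}$.
\end{enumerate}
\end{cor}

The second statement applies, for instance, to the Legendre curve and every non-abelian simple group of order prime to $p$.

Our answer to Question~\ref{q:main} falls short of a complete one in three respects. For a fixed $q$ we show that the exceptional proportion is small, not that it tends to zero. Wild ramification is excluded. Finally, for a general twist of analytic rank one we do not construct the predicted rational point.

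Let us compare with earlier work. When the conductor is fixed and $q\to\infty$, statements of this kind follow from monodromy computations; see Katz \cite{Katz} and Ulmer \cite{Ulmer} for twists by characters. The opposite order of limits became accessible through the work of Ellenberg, Venkatesh and Westerland \cite{EVW}. Ellenberg, Li and Shusterman \cite{ELS} observed that it yields non-vanishing of quadratic Dirichlet $L$-functions after reduction modulo a large prime $\ell$, and we use the same device. The results closest to ours are those of Ellenberg--Landesman \cite{EL} and Landesman--Levy \cite{LL}, who treat $G=\ZZ/2$ under the hypotheses that $A[\ell]$ is geometrically irreducible and that $A$ has a semistable place of toric rank one. The minimalist theorem of \cite{EL} concerns $\ell^\infty$-Selmer ranks, and its analogue for analytic ranks is left open in \cite[\S1.1]{EL}. The case $G=\ZZ/2$ of Theorem~\ref{th:intro} supplies the bound on analytic ranks asked for there. For class groups in place of Selmer groups, arbitrary $G$ were studied by Liu, Wood and Zureick-Brown \cite{LWZ}. For rank growth in $S_m$-extensions of $\QQ$, see Lemke~Oliver--Thorne \cite{LOT}.

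We now describe the ingredients of the proof. As in \cite{EL}, a Selmer class with coefficients in a finite module $M$ is viewed as a covering with group $M\rtimes G$, twisted by the Galois action on $M$. The Betti numbers of the resulting moduli spaces are controlled by the stability theorem of \cite{LL}. In \cite{EL} the connected components are found by middle convolution, which is where the hypotheses on $A$ and $G$ are used. We replace this step by the following general statement.

\begin{thm}[\emph{Cf.} Theorem~\ref{th:CP}, Theorem~\ref{th:count}]\label{th:intro-CP}
When there are many branch points, two primitive Selmer classes $v$ and $v'$ lying over the same component of the Hurwitz space of $G$-coverings can be deformed into each other if and only if $v\cup v=v'\cup v'$. Consequently each Frobenius-invariant value of $v\cup v$ is taken by $1+O(q^{-1/2})$ primitive classes on average over $\Fcal_\bn(q)$, uniformly in $\bn$.
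\end{thm}

The first assertion is a twisted form of the Conway--Parker theorem, and its proof follows the pattern of Fried--V\"olklein \cite[Appendix]{FV} and Wood \cite{Wood}. Lifting invariants were related to bilinear pairings on class groups in \cite{LST}, and were extended to group schemes defined over the constant field in \cite{Santens}. In our situation the group scheme varies along the curve.

The average size of a Selmer group does not by itself bound an analytic rank, because Frobenius is not known to act semisimply. This is why we keep track of $v\cup v$. A non-trivial Jordan block at the eigenvalue $1$ produces a line of classes with $v\cup v=0$, and Theorem~\ref{th:intro-CP} shows that such a line exists with probability $O(1/\ell)$.

The paper is arranged as follows. In \S\ref{sec:Hurwitz} we recall the stability theorem and the bound on Betti numbers that it implies. In \S\ref{sec:CP} we prove the twisted Conway--Parker theorem. In \S\ref{sec:count} we transfer both results to characteristic $p$ and count Selmer classes. In \S\ref{sec:Tate} we review Tate modules and choose the prime $\ell$. The main theorem is proved in \S\ref{sec:main}, and \S\ref{sec:exa} contains examples.

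\begin{notconv}
We fix an algebraic closure $\bar k$ of $k_0$, and a bar denotes base change to $\bar k$. We write $U\coloneqq X\setminus S$, and $j$ for the inclusion of the generic point of $X$ or $\overline X$. Let $\Gamma_K$ be the absolute Galois group of $K$ and $\Gamma^\geo$ that of $K\bar k$; the latter does not depend on $k$. The geometric Frobenius of $k$ is denoted by $F$. We fix a compatible system of roots of unity in $\bar k$, which singles out a generator of every tame inertia group.

Let $\Ir(G)$ be the set of irreducible representations of $G$ over $\overline\QQ$, and write $V_\psi$ for the space of $\psi$. For each prime $\ell$ we fix an embedding $\overline\QQ\hookrightarrow\overline\QQ_\ell$. For $\bn\in\ZZ^u$ we put $|\bn|\coloneqq\sum n_j$, and $\be_j$ is the $j$th unit vector. A group written as a subscript indicates coinvariants.
\end{notconv}

\section{Review of homological stability for Hurwitz spaces}\label{sec:Hurwitz}
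Let $\Sigma$ be a compact connected oriented surface of genus $\gamma$ with boundary circles $\partial_1,\dots,\partial_s$, where $s\geqslant1$, and fix a base point $*\in\partial_1$. Let $\Conf_m(\Sigma)$ be the space of $m$-element subsets of the interior of $\Sigma$.

Let $E$ be a finite group and $d=d_1\sqcup\dots\sqcup d_u$ a union of conjugacy classes of $E$. For $\bn\in\ZZ_{>0}^u$, let $\CHur_\bn(E,d)$ be the finite covering space of $\Conf_{|\bn|}(\Sigma)$ whose fibre over $D$ is the set of \emph{surjections} $\varphi\colon\pi_1(\Sigma\setminus D,*)\to E$ that send the positively oriented loops around exactly $n_j$ points of $D$ into $d_j$, for each $j$.

\begin{thm}[Landesman--Levy {\cite[\S1.4]{LL}}]\label{th:LL}
There are constants $I,J\geqslant0$, depending only on $(\Sigma,E,d)$, such that for $i\geqslant0$ and $n_j>Ii+J$ we have
\[
\Hrm_i(\CHur_\bn(E,d),\ZZ)\cong\Hrm_i(\CHur_{\bn+\be_j}(E,d),\ZZ).
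\]
\end{thm}

In \emph{loc.\ cit.} this is proved for every finite bijective Hurwitz module over a finite rack. To obtain the form above, take the rack $d$ and the module whose $0$-set is $\Hom(\pi_1(\Sigma,*),E)$. This module is a disjoint union of minimal submodules over $d$. Our space is the union of the connected Hurwitz spaces attached to those submodules whose elements generate $E$ together with $d$.

We use Theorem~\ref{th:LL} only through the following consequence, which is derived as in \cite{EVW,EL}.

\begin{cor}\label{cor:Betti}
There is a constant $B$, depending only on $(\Sigma,E,d)$, such that $\dim\Hrm_i(\CHur_\bn(E,d),\QQ)\leqslant B^{i+1}$ for all $i\geqslant0$ and $\bn\in\ZZ^u_{>0}$.
\end{cor}
\begin{proof}
By Theorem~\ref{th:LL} we may assume that $m\coloneqq|\bn|\leqslant u(Ii+J+1)$. Put $r\coloneqq2\gamma+s-1$. The interior of $\Sigma$ is the disjoint union of an open rectangle and $r$ open intervals. Stratify $\Conf_m(\Sigma)$ by the number of points on each interval and on the successive occupied vertical lines of the rectangle. The strata are open cells, and there are at most $2^{m+r}$ of them. Our covering has degree at most $|E|^{m+r}$, so its compactly supported cohomology has total dimension at most $(2|E|)^{m+r}$. We conclude by Poincar\'e duality.
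\end{proof}

\section{Conway--Parker theorem for twisted coverings}\label{sec:CP}
We keep $\Sigma$ as in \S\ref{sec:Hurwitz} and $(G,c)$ as in the introduction. Fix an odd prime $\ell\nmid|G|$, a surjection $\rho\colon\pi_1(\Sigma,*)\to\Delta$ onto a finite group, and a finite $\FF_\ell[G\times\Delta]$-module $M$ with $M^G=0$. Set
\[
N\coloneqq M\rtimes G,\qquad E\coloneqq N\rtimes\Delta=M\rtimes(G\times\Delta),\qquad \Lambda\coloneqq(\wedge^2M)_{G\times\Delta}.
\]
Let $d_j\coloneqq\{mxm^{-1}\mid m\in M,\ x\in c_j\}$ and $d\coloneqq\bigsqcup d_j$. Each $d_j$ is a conjugacy class of both $N$ and $E$, and its elements are killed by $h\coloneqq|G|$. Since $M_G\cong M^G=0$, the set $d$ generates $N$. Let $\Ncal$ be the local system of groups on $\Sigma$ with fibre $N$ and monodromy $\rho$.

\begin{defn}\label{def:covering}
A \emph{framed covering} consists of a finite subset $D$ of the interior of $\Sigma$, an $\Ncal$-torsor $P$ on $\Sigma\setminus D$ and a point $t\in P_*$, such that the monodromy of $P$ around each point of $D$ lies in $d$ and $P$ has a section over each of $\partial_2,\dots,\partial_s$. We identify it with its monodromy homomorphism $\varphi\colon\pi_1(\Sigma\setminus D,*)\to E$, which lifts $\rho$. Its \emph{multidegree} $\bn$ counts the points of each type $d_j$. It is \emph{full} if $\varphi$ is surjective, and \emph{closed} if $t$ extends to a section over $\partial_1$.

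Let $Y_\bn$ be the space of isomorphism classes of pairs $(D,P)$ underlying a full closed framed covering of multidegree $\bn$. We write $H_\bn$ for the same space when $M=0$; it is the usual Hurwitz space of connected $G$-coverings that are trivial along the boundary.
\end{defn}

The space $Y_\bn$ is the quotient by $N$ of a union of components of $\CHur_\bn(E,d)$. Hence its Betti numbers, and likewise those of $H_\bn$, satisfy the bound of Corollary~\ref{cor:Betti}.

Let $\Sigma_D$ be obtained from $\Sigma$ by deleting small open discs around the points of $D$. A point of $Y_\bn$ is given by a $G$-covering $\theta$, which twists $M$ into a local system $M_\theta$, together with a class $v\in\Hrm^1(\Sigma_D,M_\theta)$. The local conditions in Definition~\ref{def:covering} say exactly that $v$ vanishes on every boundary circle of $\Sigma_D$. Lifting $v$ to relative cohomology and using the pairing $M_\theta\times M_\theta\to\Lambda$, we obtain
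\[
v\cup v\in\Hrm^2(\Sigma_D,\partial\Sigma_D;\Lambda)=\Lambda.
\]
This does not depend on the lift, and it is a locally constant function on $Y_\bn$.

\begin{thm}\label{th:CP}
There is $n_0$ such that the following holds if $\min_jn_j\geqslant n_0$. For each connected component $H^\alpha$ of $H_\bn$ and each $z\in\Lambda$, the locus $Y^{\alpha,z}\subset Y_\bn$ of points above $H^\alpha$ with $v\cup v=z$ is non-empty and connected.
\end{thm}

The proof occupies the remainder of this section.

\subsection*{Stabilisation}
Let $\Omega$ be the set of isotopy classes of framed coverings, and $\Omega^{\mathrm f}_\bn$ the finite subset of full ones of multidegree $\bn$. Let $\varphi_0\in\Omega$ be the trivial torsor with no branch points, so $\varphi_0=\rho$. The isotopy classes of framed coverings of a disc form the monoid
\[
\Mfr(d)\coloneqq\big\langle\,[x],\ x\in d\ \big|\ [x][y]=[xyx^{-1}][x]\,\big\rangle,
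\]
which acts on $\Omega$ by gluing a disc to $\Sigma$ next to $*$. Write $a\mapsto\bar a$ for the homomorphism $\Mfr(d)\to N$ sending $[x]$ to $x$. The action of $a$ multiplies the monodromy along $\partial_1$ by $\bar a$. The group $E$ acts on $\Mfr(d)$ by conjugating the generators. The elements $[x]^h$ are central, so
\[
\omega\coloneqq\prod_{x\in d}[x]^h
\]
is central and $E$-invariant.

\begin{lem}\label{lem:slide}
Let $\varphi\in\Omega$, and let $a\in\Mfr(d)$ satisfy $\bar a=1$. Then $a\varphi=({}^ga)\varphi$ for every $g$ in the image of $\varphi$.
\end{lem}
\begin{proof}
Enclose the branch points of $a$ in a small disc. The monodromy around this disc is trivial, so outside it the torsor is the restriction of the torsor of $\varphi$. This remains so while the disc is slid around a loop $\delta$ avoiding the branch points of $\varphi$. When the disc returns, the local monodromies inside it have been conjugated by $\varphi(\delta)^{\pm1}$.
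\end{proof}

\begin{lem}\label{lem:stable}
There is $n_0$ such that $[x]^h\colon\Omega^{\mathrm f}_\bn\to\Omega^{\mathrm f}_{\bn+h\be_j}$ is bijective for all $j$ and all $x\in d_j$, whenever $\min_in_i\geqslant n_0$.
\end{lem}
\begin{proof}
We first prove surjectivity when $n_j\geqslant h|d|$. Let $\varphi\in\Omega^{\mathrm f}_{\bn+h\be_j}$. Choosing disjoint arcs from $*$ to the branch points, write $\varphi=[x_1]\cdots[x_m]\varphi'$, where $\varphi'$ has no branch points. Some $y\in d_j$ occurs more than $h$ times among the $x_i$. The relation $[x_i][y]=[y][y^{-1}x_iy]$ lets us move the first $h$ occurrences to the front, so $\varphi=[y]^h\varphi''$. The image of $\varphi''$ still contains $y$, and so $\varphi''$ is full. Lemma~\ref{lem:slide} now gives $\varphi=[x]^h\varphi''$.

Thus, on the region $\min_i n_i\geqslant h|d|$, the function $\bn\mapsto|\Omega^{\mathrm f}_\bn|$ does not increase under $\bn\mapsto\bn+h\be_j$. In each residue class modulo $h\ZZ^u$ it attains a minimum, and it is constant on the multidegrees of that class which dominate the point where it does so. There are finitely many residue classes, and a surjection between finite sets of equal size is bijective.
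\end{proof}

\begin{lem}\label{lem:transitive}
For every $\varphi\in\Omega$ there are $a,b\in\Mfr(d)$ with $\bar a=1$ and $a\varphi=b\varphi_0$.
\end{lem}
\begin{proof}
Choose $2\gamma$ loops at $*$ and, for each $i\geqslant2$, an arc from $*$ to $\partial_i$, so that these \emph{edges} are disjoint away from $*$, avoid $D$, and cut $\Sigma$ into a disc. Fix a section $t_i$ of $P$ over $\partial_i$ for $i\geqslant2$. Transporting $t$ along an edge and comparing it with $t$ or $t_i$ at the other end, we get an element of a fibre of $\Ncal$, which we call the holonomy of the edge.

When a branch point crosses an edge, the holonomy of that edge is multiplied by the local monodromy at the point or by its inverse, and the other holonomies are unchanged. Given an edge and $x\in d$, replace $\varphi$ by $[x]^h\varphi$. Slide the $h$ new points as a block alongside the edge. This changes no holonomy, as $x^h=1$. Then push one of them across the edge. This multiplies its holonomy by the transport of $x^{\pm1}$.

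Since $d$ generates the finite group $N$, finitely many such moves make all holonomies trivial. We then have a covering $a\varphi$ with $\bar a=1$ for which $t$ extends to a section over a regular neighbourhood of the union of the edges and $\partial_2,\dots,\partial_s$. The complement of this neighbourhood is a disc meeting $\partial_1$ in an arc, and it contains all the branch points. This means that $a\varphi=b\varphi_0$ for some $b$.
\end{proof}

Let $\Ufr(d)\coloneqq\Mfr(d)[\omega^{-1}]$, which is the group with the same presentation as $\Mfr(d)$. It is graded by $\ZZ^u$. We have $g[y]g^{-1}=[\bar gy\bar g^{-1}]$, so the kernel $\Ufr_0(d)$ of $\Ufr(d)\twoheadrightarrow N$ is central. We define $\Ufr(c)\twoheadrightarrow G$ and $\Ufr_0(c)$ in the same way.

By Lemma~\ref{lem:transitive}, every \emph{closed} framed covering is of the form $g\varphi_0$ in $\Omega[\omega^{-1}]$ with $g\in\Ufr_0(d)$. Writing $g=a\omega^{-r}$ and applying Lemma~\ref{lem:slide} to $\varphi_0$, whose image is $\Delta$, we also get
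\begin{equation}\label{eq:coinv}
({}^\delta g)\varphi_0=g\varphi_0\qquad\text{for all $g\in\Ufr_0(d)$ and $\delta\in\Delta$.}
\end{equation}

\subsection*{The lifting invariant}
Let $\widehat M\coloneqq M\times\Lambda$ be the Heisenberg group with multiplication
\[
(m,z)(m',z')=(m+m',\,z+z'+\tfrac12\,m\wedge m').
\]
The group $G\times\Delta$ acts on it through the first coordinate. Then $\widehat N\coloneqq\widehat M\rtimes\Ufr(c)$ is a $\Delta$-equivariant central extension of $N$ by
\[
C\coloneqq\Lambda\times\Ufr_0(c),
\]
and $\Delta$ acts trivially on $C$. For $y=mxm^{-1}\in d$ with $x\in c$, put $\hat y\coloneqq(m,0)[x](m,0)^{-1}$. This is well defined, because $[x]$ commutes with $(m',z)$ when $xm'=m'$. The map $y\mapsto\hat y$ is compatible with conjugation and with the action of $\Delta$. It therefore extends to a $\Delta$-equivariant homomorphism $\lambda\colon\Ufr(d)\to\widehat N$ over $N$.

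\begin{lem}\label{lem:Schur}
The map $\lambda$ induces an isomorphism $\Ufr_0(d)_\Delta\cong C$.
\end{lem}
\begin{proof}
The inclusion $c\subset d$ and the projection $d\to c$ give a decomposition $\Ufr(d)=\Nfr\rtimes\Ufr(c)$, in which $\Nfr$ is a central extension of $M$ by a group $\Nfr_0$. We have $\Ufr_0(d)=\Nfr_0\times\Ufr_0(c)$, and $\lambda$ is the identity on the second factor and maps $\Nfr_0$ to $\Lambda$. We must show that $(\Nfr_0)_\Delta\to\Lambda$ is bijective.

The normal subgroup $\Nfr$ is normally generated by the elements $[mxm^{-1}][x]^{-1}$ with $x\in c$. Such an element is the commutator of $[x]$ with a lift of $m$ to $\Nfr$. The action of $\Ufr(c)$ on $\Nfr$ factors through $G$, and it follows that $(\Nfr^{\mathrm{ab}})_G=0$. If $Q$ is the image of $\Nfr_0$ in $\Nfr^{\mathrm{ab}}$, we have an exact sequence
\[
\Hrm_1(G,M)\to Q\to(\Nfr^{\mathrm{ab}})_G.
\]
The first term vanishes as $\ell\nmid|G|$, so $Q=0$; that is, $\Nfr_0=[\Nfr,\Nfr]$.

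Hence the commutator defines a $(G\times\Delta)$-equivariant surjection $\wedge^2M\to\Nfr_0$. As $G$ acts trivially on $\Nfr_0$, it induces a surjection $\Lambda\to(\Nfr_0)_\Delta$. The composite of this with $\lambda$ is the identity, since the commutator of $(m,0)$ and $(m',0)$ in $\widehat M$ is $(0,m\wedge m')$.
\end{proof}

Let $\widehat\Ncal$ be the local system on $\Sigma$ with fibre $\widehat N$, and let $\varphi=(D,P,t)$ be a closed framed covering. Over each boundary circle of $\Sigma_D$, the torsor $P$ has a preferred lift to an $\widehat\Ncal$-torsor. Around a branch point with monodromy $y$ we take the lift with monodromy $\hat y$. Over $\partial_i$ we choose a section of $P$ and take the trivial lift. Two sections differ by an element of $M^{\rho(\partial_i)}\rtimes G$, which lifts to a $\rho(\partial_i)$-invariant element of $\widehat N$, so the lift is independent of the section up to isomorphism. Let
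\[
\operatorname{inv}(\varphi)\in\Hrm^2(\Sigma_D,\partial\Sigma_D;C)=C
\]
be the obstruction to extending these lifts over $\Sigma_D$. It is invariant under isotopy and does not depend on $t$.

Obstructions add when surfaces are glued along circles. For a disc with monodromies $y_1,\dots,y_m$ of product $1$, the obstruction is $\hat y_1\cdots\hat y_m$; this fixes our sign convention. Therefore
\begin{equation}\label{eq:inv}
\operatorname{inv}(\varphi_0)=1,\qquad\operatorname{inv}(a\varphi)=\lambda(a)\operatorname{inv}(\varphi)\quad\text{if }\bar a=1.
\end{equation}

\begin{prop}\label{prop:inv}
If $\min_jn_j\geqslant n_0$, then $\operatorname{inv}$ is a bijection from $\pi_0(Y_\bn)$ to $\Lambda\times\Ufr_0(c)_\bn$, where the subscript indicates the elements of degree $\bn$.
\end{prop}
\begin{proof}
Let $\varphi,\varphi'\in\Omega^{\mathrm f}_\bn$ be closed, with the same invariant. Write $\varphi=g\varphi_0$ and $\varphi'=g'\varphi_0$ in $\Omega[\omega^{-1}]$, with $g,g'\in\Ufr_0(d)$. By \eqref{eq:inv} we have $\lambda(g)=\lambda(g')$. By Lemma~\ref{lem:Schur} and \eqref{eq:coinv} we get $g\varphi_0=g'\varphi_0$. So $\omega^r\varphi=\omega^r\varphi'$ for some $r$, and $\varphi=\varphi'$ by Lemma~\ref{lem:stable}.

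Conversely, any element of $\Lambda\times\Ufr_0(c)_\bn$ equals $\lambda(g)$ for some $g\in\Ufr_0(d)$ of degree $\bn$. Choose $r$ and $a\in\Mfr(d)$ with $\omega^rg=\omega a$. The covering $\omega a\varphi_0$ is closed and full. By Lemma~\ref{lem:stable} it equals $\omega^r\varphi$ for some $\varphi\in\Omega^{\mathrm f}_\bn$. This $\varphi$ is closed, and $\operatorname{inv}(\varphi)=\lambda(g)$ by \eqref{eq:inv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:CP}]
Enlarge $n_0$ so that Proposition~\ref{prop:inv} also applies to the zero module. The second coordinate of $\operatorname{inv}$ is the invariant of the underlying $G$-covering $\theta$, so it records precisely the component $H^\alpha$.

The first coordinate is the obstruction to lifting the $M_\theta$-torsor $v$ to an $\widehat M_\theta$-torsor, trivially along $\partial\Sigma_D$. Triangulate $\Sigma_D$ and represent $v$ by a $1$-cocycle vanishing on the boundary. A lift is a pair $(v,f)$, where $f$ is a $\Lambda$-valued $1$-cochain vanishing on the boundary, and by the group law of $\widehat M$ the cocycle condition reads $df=-\frac12v\cup v$. So the first coordinate of $\operatorname{inv}$ is $\frac12v\cup v$ up to a universal sign. The theorem now follows from Proposition~\ref{prop:inv}.
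\end{proof}

\section{Selmer classes with prescribed cup square}\label{sec:count}
We return to the curve $X$ over $k=\FF_q$, and assume that $p\nmid|G|$.

\begin{defn}\label{def:family}
Let $\Fcal_\bn(q)$ be the set of $G$-conjugacy classes of continuous homomorphisms $\theta\colon\Gamma_K\to G$ with $\theta(\Gamma^\geo)=G$ that are unramified at $S$ and ramified at exactly $|\bn|$ points of $\overline X$, the generator of inertia being sent into $c_j$ at $n_j$ of them. We write $L$ for the extension cut out by $\theta$.
\end{defn}

Let $\ell\nmid p|G|$ be an odd prime. Let $M$ be a finite $\FF_\ell[\Gamma_K\times G]$-module with $M^G=0$, on which the action $\rho$ of $\Gamma_K$ is unramified outside $S$ and tame at $S$. Put $\Delta\coloneqq\rho(\Gamma^\geo)$, and define $N$, $E$, $d$ and $\Lambda$ as in \S\ref{sec:CP}.

For $\theta\in\Fcal_\bn(q)$, the inertia groups outside $S$ generate a normal subgroup of $\Gamma^\geo$ which is killed by $\rho$. Its image under $\theta$ contains $c$, so it is all of $G$. Hence
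\begin{equation}\label{eq:disjoint}
(\theta,\rho)(\Gamma^\geo)=G\times\Delta\qquad\text{and}\qquad(\theta,\rho)(\Gamma_K)=G\times\rho(\Gamma_K).
\end{equation}
Let $M_\theta$ be $M$ with $\Gamma_K$ acting through $(\theta,\rho)$. By \eqref{eq:disjoint}, neither $M_\theta$ nor any of its subquotients has non-zero $\Gamma^\geo$-invariants or coinvariants. Put
\[
\Sel(M_\theta)\coloneqq\ker\Big(\Hrm^1(K,M_\theta)\to\prod_x\Hrm^1(I_x,M_\theta)\Big),\qquad\Hcal_\theta\coloneqq\Hrm^1(\overline X,j_*M_\theta),
\]
where $I_x$ is the inertia group at the place $x$. The Leray and Hochschild--Serre spectral sequences give
\[
\Sel(M_\theta)=\Hrm^1(X,j_*M_\theta)=\Hcal_\theta^F.
\]
The cup product is a symmetric $F$-equivariant pairing
\[
\Hcal_\theta\times\Hcal_\theta\to\Hrm^2(\overline X,\Lambda)=\Lambda(-1).
\]
We call $v\in\Sel(M_\theta)$ \emph{primitive} if it does not come from $\Hrm^1(K,M'_\theta)$ for any proper $(\Gamma_K\times G)$-submodule $M'$. If $M$ is irreducible, this just means that $v\ne0$.

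\begin{thm}\label{th:count}
There are constants $n_0$ and $\kappa$, depending only on $|G|$, $|M|$, the genus of $X$ and $|S(\bar k)|$, with the following property. Suppose that $q\geqslant\kappa^2$, that $\min_jn_j\geqslant n_0$ and that $\Fcal_\bn(q)\ne\emptyset$. Then for every $z\in\Lambda(-1)^F$ we have
\[
\Bigg|\frac1{|\Fcal_\bn(q)|}\sum_{\theta\in\Fcal_\bn(q)}\#\big\{v\in\Sel(M_\theta)\text{ primitive}\ \big|\ v\cup v=z\big\}-1\Bigg|\leqslant\frac{\kappa}{\sqrt q}.
\]
\end{thm}

We begin by matching primitive classes with full coverings.

\begin{lem}\label{lem:primitive}
A class $v\in\Sel(M_\theta)$ is primitive if and only if the associated homomorphism $\varphi\colon\Gamma_K\to M\rtimes(G\times\rho(\Gamma_K))$ maps $\Gamma^\geo$ onto $E$.
\end{lem}
\begin{proof}
The group $M'\coloneqq\varphi(\Gamma^\geo)\cap M$ is normalised by $\varphi(\Gamma_K)$, so it is a submodule by \eqref{eq:disjoint}. We have $\varphi(\Gamma^\geo)=E$ if and only if $M'=M$. If $v$ comes from a submodule $M''$, then clearly $M'\subset M''$. It remains to see that $v$ comes from $M'$.

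The image of $v$ in $\Hrm^1(\Gamma^\geo,(M/M')_\theta)$ is inflated from $\Hrm^1(G\times\Delta,M/M')$. This group vanishes, because $\ell\nmid|G|$ and $(M/M')^G=0$. Restriction from $\Gamma_K$ to $\Gamma^\geo$ is injective on $\Hrm^1(K,(M/M')_\theta)$, as there are no geometric invariants. So $v$ dies in $\Hrm^1(K,(M/M')_\theta)$, as required.
\end{proof}

Let $\Ncal$ be the finite \'etale group scheme over $U$ obtained by twisting $N$ by $\rho$, and put $m\coloneqq|\bn|$. We assume from now on that $\Fcal_\bn(q)\ne\emptyset$. Then the multiset of conjugacy classes described by $\bn$ is stable under $q$th powers.

\begin{prop}\label{prop:moduli}
\begin{enumerate}
\item\label{prop:moduli:exist} There is a finite \'etale $k$-morphism $Y\to\Conf_m(U)$ whose fibre at a geometric point $D$ is the set of isomorphism classes of $\Ncal$-torsors on $\overline U\setminus D$ that have monodromy group $E$, are trivial on the punctured henselian discs at $S$, and have $n_j$ branch points of type $d_j$ for each $j$. Write $H$ for the scheme $Y$ when $M=0$.
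\item\label{prop:moduli:top} Let $\min_jn_j\geqslant n_0$. For each component $H^\alpha$ of $\overline H$ and each $z\in\Lambda(-1)$, the locus $Y^{\alpha,z}\subset\overline Y$ above $H^\alpha$ on which $v\cup v=z$ is a connected component of $\overline Y$. For a suitable prime $\ell'\ne p$, the $i$th $\ell'$-adic Betti numbers of $H^\alpha$ and $Y^{\alpha,z}$ are at most $B^{i+1}$.
\end{enumerate}
Here $n_0$ and $B$ depend only on $|G|$, $|M|$, the genus of $X$ and $|S(\bar k)|$.
\end{prop}
\begin{proof}
Let $R$ be the ring of Witt vectors of $\bar k$, and lift $(\overline X,\overline S)$ to a smooth proper marked curve $(\mathcal X,\mathcal S)$ over $R$. Put $\mathcal U\coloneqq\mathcal X\setminus\mathcal S$. The $\Delta$-covering of $\overline X$ defined by $\rho$ is tame. It therefore lifts to a $\Delta$-covering $\mathcal X'\to\mathcal X$ of smooth proper $R$-curves, \'etale over $\mathcal U$; \emph{cf.} \cite[XIII, \S2]{SGA1}. In particular $\Ncal$ lifts to $\mathcal U$.

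Let $\mathcal V\to\Conf_m(\mathcal U)$ be the family with fibres $\mathcal U\setminus D$, and $\mathcal V'$ its inverse image in $\mathcal X'\times\Conf_m(\mathcal U)$. Then $\mathcal V'$ is the complement of a relatively \'etale divisor in a smooth proper family of curves. Since $p\nmid|N|$, the groupoids of $N$-torsors on its geometric fibres are finite and locally constant \cite[XIII, 2.9]{SGA1}. An $\Ncal$-torsor on a fibre of $\mathcal V$ is an $N$-torsor on the fibre of $\mathcal V'$ together with a descent datum for $\Delta$. So the sheaf of isomorphism classes of $\Ncal$-torsors on the fibres is represented by a finite \'etale covering of $\Conf_m(\mathcal U)$, compatibly with base change.

The conditions in (\ref{prop:moduli:exist}) are locally constant, and so cut out an open and closed subscheme $\mathcal Y$ of this covering. Over $\bar k$ they are stable under Frobenius, and the sheaf of torsors is defined over $k$. Hence the special fibre of $\mathcal Y$ descends to the required $k$-scheme $Y$.

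Embed $R$ in $\CC$. Then $\mathcal Y(\CC)$ is the space $Y_\bn$ of \S\ref{sec:CP}, where $\Sigma$ is the compact surface with interior $\mathcal U(\CC)$. Only finitely many topological data $(\Sigma,G,c,M,\rho)$ can occur once the four listed quantities are fixed. So Corollary~\ref{cor:Betti} and Theorem~\ref{th:CP} hold with constants of the stated kind.

To pass to the special fibre we use \cite[Proposition~7.7]{EVW}. It says that for a finite \'etale covering of the complement of a relative normal crossings divisor in a smooth proper $R$-scheme, the geometric generic and special fibres have isomorphic cohomology with coefficients in $\ZZ/\ell'$, equivariantly for any finite group of automorphisms. The ordered configuration space of $\mathcal U$ is such a complement. Indeed, with $s=|S(\bar k)|$, it is the interior of the fibre over $\mathcal S$ of the map $\mathcal X[m+s]\to\mathcal X[s]$ of Fulton--MacPherson spaces \cite{FM}.

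Take $\ell'>m$ so large that the integral cohomology of the complex fibres has no $\ell'$-torsion, and pass to invariants under the symmetric group. We find that for every open and closed subscheme of $\mathcal Y$, the special and complex fibres have equally many components, and the $\ell'$-adic Betti numbers of the former are at most the Betti numbers of the latter. A connected component of $\mathcal Y$ thus has a non-empty special fibre, hence an $R$-point, hence connected geometric fibres. This identifies $\pi_0(\overline Y)$ with $\pi_0(Y_\bn)$, compatibly with the same identification for $H$. Finally, $v\cup v$ is locally constant on $\mathcal Y$, since cup products commute with specialisation. Claim~(\ref{prop:moduli:top}) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:count}]
A $k$-point of $Y$ is a divisor $D$ over $k$ together with a Frobenius-invariant isomorphism class of torsors on $\overline U\setminus D$. As $\Gal(\bar k/k)=\widehat\ZZ$, the descents of such a class to $U\setminus D$ have total mass $1$ when each is weighted by the inverse order of its automorphism group.

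An $\Ncal$-torsor on $U\setminus D$ is a $G$-torsor $\theta$ together with an $M_\theta$-torsor. The former has automorphism group the centre $Z(G)$, and the latter has no non-trivial automorphisms. Let $Y^z\subset Y$ be the locus where $v\cup v=z$, which is defined over $k$. By Lemma~\ref{lem:primitive} we obtain
\begin{align*}
|Z(G)|\cdot|H(k)|&=|\Fcal_\bn(q)|,\\
|Z(G)|\cdot|Y^z(k)|&=\sum_{\theta\in\Fcal_\bn(q)}\#\{v\in\Sel(M_\theta)\text{ primitive}\mid v\cup v=z\}.
\end{align*}

If $H^\alpha$ is not stable under $F$, then neither $H^\alpha$ nor $Y^{\alpha,z}$ contains a $k$-point. If it is stable, then both are smooth geometrically connected $k$-varieties of dimension $m$. Let $W$ be either of them. By Deligne \cite{Deligne}, $F$ has weights at least $i$ on $\Hrm^i(\overline W,\QQ_{\ell'})$. The trace formula and Poincar\'e duality therefore give
\begin{equation}\label{eq:points}
\big|\,q^{-m}|W(k)|-1\,\big|\leqslant\sum_{i\geqslant1}B^{i+1}q^{-i/2}\leqslant2B^2q^{-1/2}\qquad\text{if }\sqrt q\geqslant2B.
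\end{equation}
Summing over the stable $\alpha$ and dividing, we obtain the theorem with $\kappa=8B^2$.
\end{proof}

\section{Review of Tate modules and Hasse--Weil--Artin $L$-functions}\label{sec:Tate}
From now on Assumption~\ref{ass:tame} is in force. For a simple $\End(A/K)\otimes\overline\QQ$-module $\sigma$ and a prime $\ell\ne p$, put
\[
V_\sigma\coloneqq\Hom_{\End(A/K)\otimes\overline\QQ}(\sigma,V_\ell A\otimes\overline\QQ_\ell).
\]
The representation $V_\ell A$ of $\Gamma_K$ is semisimple with commutant $\End(A/K)\otimes\QQ_\ell$; see \cite{Zarhin} for this theorem of Zarhin and Mori. So $V_\sigma$ is irreducible. For $\theta\in\Fcal_\bn(q)$ and $\psi\in\Ir(G)$ we set
\[
L(A_\sigma,\psi,s)\coloneqq\prod_x\det\big(1-q_x^{1-s}\Frob_x\mid(V_\sigma\otimes V_\psi)^{I_x}\big)^{-1},
\]
where $\Frob_x$ is the geometric Frobenius and $q_x$ the order of the residue field at $x$. If $\psi\ne\triv$ there are no geometric invariants or coinvariants, so
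\begin{equation}\label{eq:L}
L(A_\sigma,\psi,s)=\det\big(1-q^{1-s}F\mid\Hrm^1(\overline X,j_*(V_\sigma\otimes V_\psi))\big).
\end{equation}

The Euler factors outside $S$ do not depend on $\ell$, since endomorphisms of the reductions of $A$ have rational traces independent of $\ell$. No Euler factor has a zero or pole at $s=1$. Hence the order of vanishing at $s=1$ does not depend on $\ell$. Neither does the property that $(\sigma,\psi)$ is symplectic, as the existence and the sign of a self-duality of $V_\sigma$ can be read off from the Rosati involution.

If $(\sigma,\psi)$ is symplectic, then $F$ acts orthogonally on the space in \eqref{eq:L}. The root number is then
\begin{equation}\label{eq:parity}
w(A_\sigma,\psi)=\det(-F)=(-1)^{\ord_{s=1}L(A_\sigma,\psi,s)}.
\end{equation}

Let $r_\an(\psi)\coloneqq\ord_{s=1}L(A,\psi,s)$, and let $r_\alg(\psi)$ be the multiplicity of $\psi$ in $A(L)\otimes\overline\QQ$. We shall use the following result.

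\begin{thm}[\emph{cf.} \cite{KT}, {\cite[Theorem~8.2]{BKK}}]\label{th:KT}
We have $r_\alg(\psi)\leqslant r_\an(\psi)$. Equality holds for all $\psi\in\Ir(G)$ if and only if $\Sha(A/L)$ is finite, and in that case the full BSD conjecture holds for $A/L$.
\end{thm}

We next choose $\ell$. It is essential to do this independently of $k$. As $k$ varies, only finitely many rings $\End(A/K)$ occur, because $\Gal(\bar k/k_0)$ acts on $\End(A/K_0\bar k)$ through a finite quotient. Fix a number field that splits $\QQ G$ and all the algebras $\End(A/K)\otimes\QQ$.

\begin{defn}\label{def:good}
A prime $\ell>2\dim A$ with $\ell\nmid2p|G|$ is \emph{good} if the following hold.
\begin{enumerate}
\item\label{good:split} It splits completely in the above number field, and each $\End(A/K)\otimes\ZZ_\ell$ is a maximal order.
\item\label{good:comp} It divides neither the degree of a fixed polarisation of $A$ nor the order of any geometric component group of the N\'eron model.
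\item\label{good:CHT} The group $\Gamma^\geo$ acts semisimply on $A[\ell]$, and
\[
(T_\ell A\otimes T_\ell A)^{\Gamma^\geo}\otimes\FF_\ell=(A[\ell]\otimes A[\ell])^{\Gamma^\geo}.
\]
\end{enumerate}
\end{defn}

Condition~(\ref{good:CHT}) holds for all large $\ell$ by Cadoret, Hui and Tamagawa \cite[Theorems~1.1 and~1.3]{CHT}. So there are infinitely many good primes.

Let $\ell$ be good and $\psi\ne\triv$. By (\ref{good:split}), a primitive idempotent of $\End(A/K)\otimes\ZZ_\ell$ cuts out a direct summand $T_\sigma$ of $T_\ell A$ with $T_\sigma\otimes\overline\QQ_\ell\cong V_\sigma$, and $\psi$ is realised on a $\ZZ_\ell$-lattice $T_\psi$. Put
\begin{equation}\label{eq:M}
T\coloneqq T_\sigma\otimes T_\psi,\qquad M\coloneqq T/\ell T,\qquad\Bfr\coloneqq\Hom_{\Gamma^\geo\times G}(\wedge^2T,\ZZ_\ell(1)).
\end{equation}
The module $M$ satisfies the hypotheses of \S\ref{sec:count}.

\begin{lem}\label{lem:good}
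\begin{enumerate}
\item\label{lem:good:irr} The $(\Gamma_K\times G)$-module $M$ is absolutely irreducible.
\item\label{lem:good:Lambda} The action of $F$ on $\Lambda(-1)$ is semisimple, and $\dim\Lambda(-1)^F\leqslant1$.
\item\label{lem:good:lift} The $F$-module $\Bfr/\ell\Bfr$ is dual to $\Lambda(-1)$.
\item\label{lem:good:H} For $\theta\in\Fcal_\bn(q)$, the $\ZZ_\ell$-module $\Hrm^1(\overline X,j_*T_\theta)$ is free, with reduction $\Hcal_\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
The polarisation makes $T_\ell A$ geometrically self-dual. So by Definition~\ref{def:good}(\ref{good:CHT}), taking $\Gamma^\geo$-invariants commutes with reduction modulo $\ell$ for $\End(T_\sigma)$ and for the module of bilinear forms on $T_\sigma$.

As $V_\sigma$ is irreducible and $\Gamma_K/\Gamma^\geo$ is procyclic, Clifford theory shows that $V_\sigma|_{\Gamma^\geo}$ is a sum of $r\leqslant2\dim A$ distinct irreducible representations, permuted cyclically by $F$. So $\Ocal\coloneqq\End_{\Gamma^\geo}(T_\sigma)$ is commutative of rank $r$. Its reduction is $\End_{\Gamma^\geo}(T_\sigma/\ell)$, which is semisimple. Hence $\Ocal$ is \'etale over $\ZZ_\ell$, and $F$ permutes the $r$ homomorphisms $\Ocal\to\overline\FF_\ell$ cyclically. Since $T_\psi/\ell$ is absolutely irreducible, we conclude that
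\[
M\otimes\overline\FF_\ell=W_1\oplus\dots\oplus W_r,
\]
where the $W_i$ are distinct irreducible $(\Gamma^\geo\times G)$-modules, permuted cyclically by $F$. This proves (\ref{lem:good:irr}).

The space $\Lambda\otimes\overline\FF_\ell$ is spanned by the images of the spaces $(W_i\otimes W_{i'})_{\Gamma^\geo\times G}$. These have dimension at most one and are stable under $F^r$. So $F^r$ is diagonalisable on $\Lambda(-1)$, and then so is $F$ because $\ell\nmid r$. The dimension of $\Lambda(-1)^F$ is that of the space of $(\Gamma_K\times G)$-equivariant alternating pairings $M\times M\to\FF_\ell(1)$. This is at most one by (\ref{lem:good:irr}) and Schur's lemma, which proves (\ref{lem:good:Lambda}).

Claim~(\ref{lem:good:lift}) follows from the first paragraph, as $\ell\nmid2|G|$.

For (\ref{lem:good:H}), we note that $T_\theta^{I_x}/\ell=M_\theta^{I_x}$ at every place $x$. Outside $S$ this holds because $I_x$ acts through $G$. At $x\in S$ inertia acts trivially on $T_\psi$, and the cokernel of $(T_\ell A)^{I_x}/\ell\to A[\ell]^{I_x}$ is the $\ell$-torsion of the component group, which is zero. So $j_*T_\theta/\ell=j_*M_\theta$. The latter sheaf has no $\Hrm^0$ or $\Hrm^2$ on $\overline X$, and the claim follows from the long exact sequence.
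\end{proof}

\section{The order of vanishing of Hasse--Weil--Artin $L$-functions}\label{sec:main}
Fix a good prime $\ell$, a simple module $\sigma$ and a non-trivial $\psi\in\Ir(G)$, and let $M$ be as in \eqref{eq:M}.

\begin{defn}\label{def:exc}
We say that $\theta\in\Fcal_\bn(q)$ is \emph{exceptional} for $(\sigma,\psi)$ if $\dim\Sel(M_\theta)\geqslant2$, or if $\Sel(M_\theta)$ contains a class $v\ne0$ with $v\cup v=0$.
\end{defn}

\begin{prop}\label{prop:nonexc}
Suppose that $\theta$ is not exceptional for $(\sigma,\psi)$. Then $L(A_\sigma,\psi,s)$ vanishes to order at most one at $s=1$, and it does not vanish there unless $(\sigma,\psi)$ is symplectic.
\end{prop}
\begin{proof}
Put $V\coloneqq V_\sigma\otimes V_\psi$. Let $\nu$ be the dimension of the generalised $1$-eigenspace of $F$ on $\Hcal_\theta$. By Lemma~\ref{lem:good}(\ref{lem:good:H}), $\nu$ is the number of eigenvalues of $F$ on $\Hrm^1(\overline X,j_*V)$, counted with multiplicity, that reduce to $1$. By \eqref{eq:L} the order of vanishing is at most $\nu$. If $\Sel(M_\theta)=0$ then $\nu=0$ and we are done.

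Otherwise $\Sel(M_\theta)=\Hcal_\theta^F$ is spanned by one class $v$, and $v\cup v\ne0$. If $\nu\geqslant2$, then $v=(F-1)v'$ for some $v'\in\Hcal_\theta$. Since $Fv=v$, this gives
\[
v\cup v=(F-1)(v'\cup v)\in\Lambda(-1)^F\cap(F-1)\Lambda(-1).
\]
The intersection is zero by Lemma~\ref{lem:good}(\ref{lem:good:Lambda}), a contradiction. Hence $\nu=1$.

It remains to show that $(\sigma,\psi)$ is symplectic if $1$ is an eigenvalue of $F$ on $\Hrm^1(\overline X,j_*V)$. As $v\cup v\ne0$, we have $\Lambda(-1)^F\ne0$. By Lemma~\ref{lem:good}(\ref{lem:good:lift}), $F$ has an eigenvector $\beta\in\Bfr\otimes\overline\QQ_\ell$ whose eigenvalue reduces to $1$. This $\beta$ is an alternating pairing $V\times V\to\overline\QQ_\ell(1)$ that is equivariant up to a character of $\Gal(\bar k/k)$. Its radical is stable under $\Gamma_K\times G$, so $\beta$ is non-degenerate.

By Poincar\'e duality, $\beta$ induces a perfect pairing on $\Hrm^1(\overline X,j_*V)$ with $\langle Fa,Fb\rangle=\mu\langle a,b\rangle$. Here $\mu$ reduces to $1$, and $\mu=1$ if and only if $\beta$ is $\Gamma_K$-equivariant. The eigenvalues of $F$ are therefore permuted by $\alpha\mapsto\mu/\alpha$. If $1$ is an eigenvalue then so is $\mu$, and $\nu=1$ forces $\mu=1$.
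\end{proof}

We can now prove the main result.

\begin{thm}\label{th:main}
Suppose that Assumption~\ref{ass:tame} holds, and let $\ell$ be a good prime. There are $q_0$ and $n_0$, depending only on $\ell$, $|G|$, $\dim A$, the genus of $X_0$ and $|S(\bar k)|$, with the following property. If $q\geqslant q_0$ and $\min_jn_j\geqslant n_0$, then all but at most
\[
\frac{8\,|G|\dim A}{\ell-1}\,|\Fcal_\bn(q)|
\]
of the $\theta\in\Fcal_\bn(q)$ satisfy
\begin{equation}\label{eq:minimal}
\ord_{s=1}L(A_\sigma,\psi,s)=
\begin{cases}
1&\text{if $(\sigma,\psi)$ is symplectic and $w(A_\sigma,\psi)=-1$,}\\
0&\text{otherwise,}
\end{cases}
\end{equation}
for all $\sigma$ and all non-trivial $\psi\in\Ir(G)$.
\end{thm}

As there are arbitrarily large good primes, and the notion of a good prime does not involve $k$, this implies Theorem~\ref{th:intro}.

\begin{proof}
We may assume that $\Fcal_\bn(q)\ne\emptyset$. Fix $(\sigma,\psi)$. By Lemma~\ref{lem:good}(\ref{lem:good:irr}), every non-zero class in $\Sel(M_\theta)$ is primitive. The order of $M$ is at most $\ell^{2|G|\dim A}$. So Theorem~\ref{th:count} provides $q_0$ and $n_0$ of the required kind such that, for each $z\in\Lambda(-1)^F$, the average number of non-zero $v\in\Sel(M_\theta)$ with $v\cup v=z$ is at most $2$.

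If there is one non-zero $v$ with $v\cup v=0$, then there are at least $\ell-1$ of them. This therefore happens for a proportion of at most $2/(\ell-1)$ of the $\theta$. By Lemma~\ref{lem:good}(\ref{lem:good:Lambda}) there are at most $\ell$ values of $z$, so the average number of all non-zero classes is at most $2\ell$. Hence $\dim\Sel(M_\theta)\geqslant2$ for a proportion of at most
\[
\frac{2\ell}{\ell^2-1}\leqslant\frac2{\ell-1}.
\]
Thus the proportion of $\theta$ that are exceptional for $(\sigma,\psi)$ is at most $4/(\ell-1)$.

There are at most $2|G|\dim A$ pairs $(\sigma,\psi)$. If $\theta$ is exceptional for none of them, then \eqref{eq:minimal} follows from Proposition~\ref{prop:nonexc} and \eqref{eq:parity}.
\end{proof}

\begin{rmk}\label{rmk:sign}
Suppose that $\End(A/K)=\ZZ$. Then there is only one $\sigma$, and $(\sigma,\psi)$ is symplectic exactly when $\psi$ is orthogonal. For such $\psi$ we have
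\begin{equation}\label{eq:sign}
w(A,\psi)=w(A/K)^{\dim\psi}\prod_{x\in S}\det\psi(\Frob_x)^{a_x},
\end{equation}
where $x$ runs over the places of $K$ above $S$ and $a_x$ is the conductor exponent of $A$. This is the usual formula for a twist with disjoint ramification. Indeed, $w(A,\psi)$ is a product of local root numbers \cite{Laumon}, which are computed by the rules in \cite[\S3.4]{Tate79}. At $x\in S$ the local factor is $w_x(A)^{\dim\psi}\det\psi(\Frob_x)^{a_x}$. At the other places it is $(\det\psi)_x(-1)^{\dim A}$, and these multiply to $1$ by reciprocity.
\end{rmk}

\begin{cor}\label{cor:BSD}
Let $L$ be an extension for which \eqref{eq:minimal} holds for all $\sigma$ and all $\psi\ne\triv$.
\begin{enumerate}
\item\label{cor:BSD:stable} Suppose either that $|G|$ is odd, or that $G$ has no subgroup of index $2$, $\End(A/K)=\ZZ$ and $w(A/K)=1$. Then $L(A,\psi,1)\ne0$ for all $\psi\ne\triv$ and $\rk A(L)=\rk A(K)$. Moreover $\Sha(A/L)$ is finite if and only if $\Sha(A/K)$ is. In particular, $A(L)$ and $\Sha(A/L)$ are finite if $L(A/K,1)\ne0$.
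\item\label{cor:BSD:Sm} Suppose that $G=S_m$ and that $A$ is a non-isotrivial elliptic curve with $L(A/K,1)\ne0$. Then $A$ has analytic rank at most one over $L^{S_{m-1}}$, and it satisfies the full BSD conjecture over this field.
\item\label{cor:BSD:quad} Suppose that $|G|=2$ and that $A$ is a non-isotrivial elliptic curve. Then the quadratic twist of $A$ by $L$ has analytic rank at most one and satisfies the full BSD conjecture.
\end{enumerate}
\end{cor}
\begin{proof}
A group of odd order has no non-trivial self-dual irreducible representation, so in that case no pair $(\sigma,\psi)$ with $\psi\ne\triv$ is symplectic. If $G$ has no subgroup of index $2$, then every orthogonal $\psi$ has trivial determinant, and \eqref{eq:sign} gives $w(A,\psi)=1$. In both cases $r_\an(\psi)=0$ for $\psi\ne\triv$, so (\ref{cor:BSD:stable}) follows from Theorem~\ref{th:KT}.

In (\ref{cor:BSD:Sm}) the $L$-function of $A$ over $L^{S_{m-1}}$ is $L(A/K,s)L(A,\psi,s)$, where $\psi$ is the standard representation of dimension $m-1$. So in (\ref{cor:BSD:Sm}) and (\ref{cor:BSD:quad}) the analytic rank is at most one by \eqref{eq:minimal}. The BSD conjecture is known for an elliptic curve of analytic rank at most one over a global function field, by Theorem~\ref{th:KT} in rank zero and by the Gross--Zagier formula in rank one; see \cite{Ulmer,Qiu}.
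\end{proof}

\section{Examples}\label{sec:exa}
We first check that the families $\Fcal_\bn(q)$ are large, and then spell out our results for a specific curve.

\begin{rmk}\label{rmk:nonempty}
The centre of $\Ufr(c)$ has finite index, so its commutator subgroup has finite order $b$. Its abelianisation is $\ZZ^u$. Suppose that $\min_jn_j\geqslant n_0$. By Proposition~\ref{prop:inv} with $M=0$, the space $H_\bn$ has at most $b$ components, and it is non-empty exactly when $\prod_jc_j^{n_j}$ is trivial in $G^{\mathrm{ab}}$.

Let $q_1\equiv1\bmod|G|$ be a power of $|k_0|$, and let $q$ be a power of $q_1^{b!}$. Then the scheme $H$ is defined over $\FF_{q_1}$ for every $\bn$, and all its geometric components are defined over $\FF_q$. If $q$ is large, \eqref{eq:points} shows that $|\Fcal_\bn(q)|\geqslant\frac12q^{|\bn|}$ for every $\bn$ satisfying the above conditions.
\end{rmk}

\begin{exa}\label{exa:simple}
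Let $p$ be odd, and let $A$ be the Legendre curve
\[
y^2=x(x-1)(x-t)
\]
over $\FF_p(t)$, with $S=\{0,1,\infty\}$. Its reduction is tame, and its conductor is $(0)+(1)+2(\infty)$. As this has degree $4$, we have $L(A/K,s)=1$ for every $k$.

Let $G$ be a non-abelian simple group of order prime to $p$, and $c$ any non-trivial conjugacy class. By Corollary~\ref{cor:BSD}(\ref{cor:BSD:stable}), if $q$ is large in terms of $\varepsilon$, then $A(L)$ and $\Sha(A/L)$ are finite for a proportion of at least $1-\varepsilon$ of the $L\in\Fcal_n(q)$, for all large $n$. For these non-solvable extensions the finiteness hypothesis in the main theorems of \cite{BKK} and \cite{KTTT} is satisfied.
\end{exa}

\begin{exa}\label{exa:Sm}
Keep the same curve, and take $G=S_m$ with $m<p$ and $c$ the class of transpositions. The fields $K'=L^{S_{m-1}}$ are then the function fields of the simply branched coverings of $\mathbb P^1$ of degree $m$ that are unramified over $0$, $1$ and $\infty$. Let $r_0$ and $r_1$ be the numbers of places of $K'$ above $0$ and $1$. By \eqref{eq:sign}, the root number of $A/K'$ is $(-1)^{r_0+r_1}$.

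So for $q$ and $n$ large, a proportion of at least $1-\varepsilon$ of these fields have the following properties: $\Sha(A/K')$ is finite, and $A(K')$ has rank $0$ if $r_0\equiv r_1\bmod2$ and rank $1$ otherwise.
\end{exa}

\end{document}
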